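# The two halves of property (β) are not coarse Lipschitz rigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Banach space has an equivalent norm with Rolewicz's property (β) exactly when it is reflexive and admits both an asymptotically uniformly smooth (AUS) norm and an asymptotically uniformly convex (AUC) norm. This class is stable under coarse Lipschitz embeddings. We prove that neither half is stable on its own. Reflexive spaces of arbitrarily large countable Szlenk index coarse Lipschitz embed into reflexive AUS spaces, which answers a problem of Godefroy, Lancien and Zizler. AUC renormability is not even preserved by uniform homeomorphisms between separable reflexive spaces. In contrast, it is stable under coarse Lipschitz embeddings among separable reflexive spaces of nontrivial type.

## 1. Introduction

All spaces are real. The asymptotic moduli of an infinite-dimensional space $X$ are
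$$\bar\rho_X(t)=\sup_{x\in S_X}\inf_{W}\sup_{y\in S_W}\|x+ty\|-1,\qquad \bar\delta_X(t)=\inf_{x\in S_X}\sup_{W}\inf_{y\in S_W}\|x+ty\|-1,$$
where $W$ runs over the closed subspaces of finite codimension. The norm is AUS if $\bar\rho_X(t)=o(t)$. It is AUC if $\bar\delta_X(t)>0$ for all $t>0$, and AUC of power type $q$ if $\bar\delta_X(t)\ge ct^q$ on $[0,1]$ for some $c>0$.

A map $f$ between Banach spaces is a *coarse Lipschitz embedding* if, for some $a,A,b>0$,
$$a\|x-y\|-b\le\|f(x)-f(y)\|\le A\|x-y\|+b .$$
Every uniform homeomorphism between Banach spaces is such an embedding.

### Previous results

Baudier, Kalton and Lancien [BKL] proved that the class of separable reflexive spaces that are both AUS and AUC renormable is stable under coarse Lipschitz embeddings. Dilworth, Kutzarova, Lancien and Randrianarivony [DKLR] extended this result, and the identification of this class with the (β)-renormable spaces, to arbitrary density. For the two halves separately, the following was known.

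*Smoothness.* AUS renormability is preserved by uniform homeomorphisms [GKL]. A space that coarse Lipschitz embeds into a reflexive AUS space is reflexive [BKL], and its spreading and asymptotic models satisfy upper $\ell_p$-estimates [KR, BL]. Whether it must be AUS renormable is Problem 2 of Godefroy, Lancien and Zizler [GLZ]. The question is repeated in [BLMS, Problem 5.8] and [F, Problem 2].

*Convexity.* Kalton [K2] showed that lower estimates for spreading models pass through coarse Lipschitz embeddings into AUC spaces. Among reflexive spaces with unconditional asymptotic structure, AUC renormability is characterized by non-embeddability of the countably branching diamonds [B+], and is therefore stable there. That characterization fails for general reflexive spaces [O1]. To my knowledge, it was not known whether AUC renormability is preserved by coarse Lipschitz embeddings, or even by uniform homeomorphisms.

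### New results

**Theorem A.** Let $1<p<\infty$ and let $\alpha$ be a countable ordinal. There are reflexive spaces $X,Y$ with 1-unconditional bases such that $X$ coarse Lipschitz embeds into $Y$ and
$$\mathrm{Sz}(X)>\alpha,\qquad \bar\rho_Y(t)\le(1+t^p)^{1/p}-1 .$$
For $\alpha\ge\omega$, the space $X$ has no equivalent AUS norm.

**Theorem B.** Let $1<q<2$. There are uniformly homeomorphic separable reflexive spaces $X,Y$ such that $\bar\delta_Y(t)\ge(1+t^q)^{1/q}-1$, while $X$ has no equivalent AUC norm.

These theorems complete the following table for reflexive spaces.

| Renormability | Stable under uniform homeomorphisms | Stable under coarse Lipschitz embeddings |
|---|---|---|
| (β) | yes [BKL, DKLR] | yes [BKL, DKLR] |
| AUS | yes [GKL] | **no** (Theorem A) |
| AUC | **no** (Theorem B) | **no** (Theorem B) |

The spaces in Theorem B have trivial type, and the next theorem shows that this is unavoidable. Say that $X$ has the *uniform weak Banach–Saks property* if for every $\eta>0$ there is $m$ such that every weakly null sequence in $B_X$ has a subsequence $(x_n)$ with
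$$\|x_{n_1}+\dots+x_{n_m}\|\le\eta m\qquad(n_1<\dots<n_m).$$

**Theorem C.** Let $X$ be separable and reflexive, with the uniform weak Banach–Saks property. If $X$ coarse Lipschitz embeds into a reflexive AUC space $Y$, then $X$ is AUC renormable. If $Y$ is AUC of power type $q$, then $X$ has an equivalent AUC norm of power type $r$ for every $r>q$.

Moreover, the class of separable reflexive AUC renormable spaces of nontrivial type is stable under coarse Lipschitz embeddings.

A central aim of the Kalton program [BL] is to characterize asymptotic properties by the embeddability of graphs. Theorems A and B rule this out for both properties. For AUC, this extends the negative result of [O1] from diamonds to all families of graphs.

**Corollary D.** Let $\mathcal P$ be AUS renormability or AUC renormability. There is no family of uniformly discrete metric spaces such that a separable reflexive space fails $\mathcal P$ if and only if it contains the members of the family with uniformly bounded distortion.

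*Proof.* Take $X,Y$ and the embedding $f$ from Theorem A or B. Given a bi-Lipschitz copy of a uniformly discrete space in $X$, dilate it until all nonzero distances exceed $2b/a$, and apply $f$. The distortion grows by a factor depending only on $f$. Thus any family that embeds uniformly into $X$, which fails $\mathcal P$, also embeds uniformly into $Y$, which has $\mathcal P$. ∎

### Notation and standard facts

For a weak\*-compact set $D\subset X^*$, let $s_\theta D$ be what remains after removing all relatively weak\*-open subsets of diameter less than $\theta$. Iterate, taking intersections at limit ordinals. Then $\mathrm{Sz}(X,\theta)$ is the least $\beta$ with $s_\theta^\beta B_{X^*}=\emptyset$, and $\mathrm{Sz}(X)=\sup_\theta \mathrm{Sz}(X,\theta)$. For separable $X$ we use two renorming theorems.

**(R1)** $X$ is AUS renormable if and only if $\mathrm{Sz}(X)\le\omega$. A reflexive $X$ is AUC renormable if and only if $\mathrm{Sz}(X^*)\le\omega$. See [KOS] and [DKLR, §2].

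**(R2)** If $X$ is reflexive and $\mathrm{Sz}(X^*,\theta)\le C\theta^{-q}$ for $0<\theta<1$, then $X$ has an equivalent AUC norm of power type $r$ for each $r>q$ [GKL].

Trees consist of finite sequences of natural numbers, ordered by extension. We write $t^-$ for the predecessor of $t$, and $[s,t]=\{r:s\le r\le t\}$.

## 2. Proof of Theorem A

The domain is a classical Baire sum over a well-founded tree. As in Aharoni's embedding into $c_0$ [A], the coordinates of our map are truncated distance functions.

### 2.1 The domain

Put $T_0=\{\emptyset\}$ and $T_\beta=\{\emptyset\}\cup\bigcup_n n^\frown T_{\beta_n}$, where $(\beta_n)$ lists every ordinal below $\beta$ infinitely often. We may assume $\alpha\ge1$. Let $T=T_\alpha$. A node has *rank* $\beta$ if the subtree above it is a copy of $T_\beta$.

For $x:T\to\mathbb R$ define
$$R_t(x)=\sup_{u\ge t}\|x|_{[t,u]}\|_1,\qquad \|x\|=\sup_{\mathcal A}\Big(\sum_{t\in \mathcal A}R_t(x)^p\Big)^{1/p},$$
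where $\mathcal A$ runs over the finite antichains of $T$. Let $X$ be the space of functions of finite norm, and let $X_t$ be the subspace supported on $\{u:u\ge t\}$.

The hyperplane $\{x\in X_t:x(t)=0\}$ is the $\ell_p$-sum of the spaces $X_u$ over the children $u$ of $t$. By induction on rank, $X$ is reflexive and the finitely supported functions are dense. So the unit vectors form a normalized 1-unconditional basis.

The functionals $x_t^*=\sum_{s\le t}e_s^*$ lie in $B_{X^*}$. If $t$ is not a leaf, then $x^*_{t^\frown n}\to x_t^*$ weak\* and $\|x^*_{t^\frown n}-x^*_t\|=1$. Induction on $\beta$ shows that $x_t^*\in s_1^\beta B_{X^*}$ whenever $t$ has rank at least $\beta$. Hence $\mathrm{Sz}(X)>\alpha$.

### 2.2 Embedding a ball

Fix $\rho\ge1$. Choose numbers $\varepsilon_{s,t}>0$, for $s\le t$ in $T$, with $\sum\varepsilon_{s,t}^p\le1$. Let $\mathcal N_{s,t}$ be a finite $\varepsilon_{s,t}$-net of the ball of radius $\rho$ in $\ell_1([s,t])$. Put
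$$I=\{(s,t,a):s\le t,\ a\in\mathcal N_{s,t}\}.$$

For $v:I\to\mathbb R$, consider the finite sums $\big(\sum_i|v(s_i,t_i,a_i)|^p\big)^{1/p}$. Let $N_1(v)$ be their supremum over families in which the $s_i$ are pairwise incomparable. Let $N_2(v)$ be their supremum over families in which the $t_i$ are pairwise incomparable. Then $N_1\le N_2$. Define
$$Y_\rho=\{v:N_2(v)<\infty\},\qquad \|v\|=\max\{N_1(v),\rho^{-1}N_2(v)\}.$$

Let $W_t$ be the subspace supported on triples whose second entry extends or equals $t$, with the norm $N_2$. Only finitely many triples have second entry exactly $t$, so
$$W_t=\ell_\infty^{d_t}\oplus_\infty\Big(\sum_{u\text{ child of }t}W_u\Big)_{\ell_p}\qquad\text{with } d_t<\infty .$$
By induction on rank, $Y_\rho$ is reflexive and its unit vectors form a 1-unconditional basis. From the definition of the norm,
$$\|v+w\|^p\le\|v\|^p+\|w\|^p\quad\text{for disjointly supported }v,w.\tag{1}$$

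For $x\in\rho B_X$ define
$$f_\rho(x)(s,t,a)=\min\big\{R_t(x),\ \|x|_{[s,t]}-a\|_1\big\}.$$

**Lemma 1.** For $x,y\in\rho B_X$ we have $\|f_\rho(x)\|\le\|x\|$ and
$$\tfrac13\|x-y\|-2\le\|f_\rho(x)-f_\rho(y)\|\le\|x-y\|+2 .$$

*Proof.* Write $f=f_\rho$ and $w=x-y$. Since $0\le f(x)(s,t,a)\le R_t(x)$, we have $N_2(f(x))\le\|x\|$. This proves the first assertion, and gives $\rho^{-1}N_2(f(x)-f(y))\le2$. Also
$$|f(x)(s,t,a)-f(y)(s,t,a)|\le\max\{R_t(w),\|w|_{[s,t]}\|_1\}\le R_s(w).$$
So $N_1(f(x)-f(y))\le\|w\|$, and the upper bound follows.

For the lower bound, fix $s\le u$ and put $D=\|w|_{[s,u]}\|_1$. Let $t$ be the first node of $[s,u]$ with $\|w|_{[s,t]}\|_1\ge D/3$. Then
$$R_t(x)+R_t(y)\ge\|w|_{[t,u]}\|_1\ge 2D/3 .$$
By symmetry, suppose that $R_t(x)\ge D/3$. Choose $a\in\mathcal N_{s,t}$ within $\varepsilon_{s,t}$ of $y|_{[s,t]}$. Then $f(y)(s,t,a)\le\varepsilon_{s,t}$ and $f(x)(s,t,a)\ge D/3-\varepsilon_{s,t}$. Thus some coordinate $(s,t,a)$ of $f(x)-f(y)$ has absolute value at least $D/3-2\varepsilon_{s,t}$.

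Apply this to finitely many segments $[s_i,u_i]$ whose initial nodes are pairwise incomparable. Minkowski's inequality gives
$$N_1(f(x)-f(y))\ge\tfrac13\Big(\sum_i\|w|_{[s_i,u_i]}\|_1^p\Big)^{1/p}-2 .$$
The supremum of the right side is $\frac13\|w\|-2$. ∎

### 2.3 Embedding the whole space

Let $\chi$ be the piecewise affine function that is $0$ outside $(\frac14,4)$, is $1$ on $[\frac12,2]$, and is affine on the two remaining intervals. For $n\ge0$ put $\chi_n(x)=\chi(2^{-n}\|x\|)$ and $\rho_n=2^{n+2}$. Define
$$Y=\Big(\mathbb R\oplus\sum_{n\ge0}Y_{\rho_n}\Big)_{\ell_p},\qquad F(x)=\big(\|x\|,\ (\chi_n(x)f_{\rho_n}(x))_{n\ge 0}\big),$$
where a term is $0$ if $\chi_n(x)=0$. The space $Y$ is reflexive and has a 1-unconditional basis satisfying (1). Applying (1) to a finitely supported vector and the complementary coordinate subspace, and using density, gives $\bar\rho_Y(t)\le(1+t^p)^{1/p}-1$.

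Let $\|x\|\le\|y\|$ and $d=\|x-y\|$. At most eight indices $n$ contribute to $F(x)-F(y)$. For each of them $\|x\|\le\rho_n$, and $\chi_n$ is $2^{2-n}$-Lipschitz. So the $n$th term has norm at most
$$|\chi_n(x)-\chi_n(y)|\,\|x\|+\chi_n(y)(d+2)\le17d+2 .$$
Therefore $\|F(x)-F(y)\|\le137d+16$.

We claim that $\|F(x)-F(y)\|\ge d/3-2$. This is trivial if $\|y\|<1$. If $\|x\|\le\|y\|/2$, the first coordinate gives $\|y\|-\|x\|\ge d/3$. In the remaining case choose $n\ge0$ with $2^n\le\|y\|<2^{n+1}$. Then $\chi_n(x)=\chi_n(y)=1$, and Lemma 1 applies.

So $F$ is a coarse Lipschitz embedding. The last assertion of Theorem A follows from (R1). ∎

## 3. Proof of Theorem B

We construct uniformly AUC spaces $E_k$, and spaces $Z_k$ containing weakly null trees of height $k$ with bounded branch sums. Apart from finitely many coordinates, $E_k$ and $Z_k$ will be bi-Lipschitz equivalent up to an arbitrarily small additive error on the unit ball, with constants independent of $k$. We first show how such approximate equivalences yield a uniform homeomorphism.

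### 3.1 A gluing lemma

This is a variant of the method of Ribe [R2] and Kalton [K3]. We give a full proof.

A *path* is a family $(h_s)$ of positively homogeneous maps between two Banach spaces, indexed by a closed interval of length one. It *satisfies* $(L,\varepsilon)$ if
$$\|h_sx-h_ty\|\le L\|x-y\|+(L|s-t|+\varepsilon)(\|x\|+\|y\|)$$
for all $s,t,x,y$. In that case $\|h_sx\|\le(L+\varepsilon)\|x\|$. A path is *tame* if for every $\delta>0$ it satisfies $(L_\delta,\delta)$ for some $L_\delta$. Single maps are regarded as constant paths.

An *$(L,\varepsilon)$-isotopy* is a path of bijections such that both $(h_s)$ and $(h_s^{-1})$ are tame and satisfy $(L,\varepsilon)$. A constant one is an *$(L,\varepsilon)$-equivalence*. We need two observations.

* **Composition.** Suppose that $(g_s)$ satisfies $(L,\varepsilon)$, that $(h_s)$ satisfies $(L',\varepsilon')$, and that $\|h_sx\|\le M\|x\|$. Then $(g_sh_s)$ satisfies $(L(L'+M),\,L\varepsilon'+M\varepsilon)$. Choosing first $\varepsilon$ and then $\varepsilon'$ shows that compositions of tame paths are tame.
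* **Direct sums.** By Minkowski's inequality, an $\ell_q$-sum of paths satisfying $(L,\varepsilon)$ satisfies $(L,\varepsilon)$. Hence an $\ell_q$-sum of copies of one tame path is tame. So is an $\ell_q$-sum of tame maps satisfying $(L,\varepsilon_k)$ with $\varepsilon_k\to0$.

**Lemma 2.** Suppose there is $L$ such that for every $\varepsilon>0$ there is an $(L,\varepsilon)$-equivalence $U\to V$. Then $\ell_q(U)$ and $\ell_q(V)$ are uniformly homeomorphic.

*Proof.* Below, $C$ denotes varying constants depending only on $L$. For $n\ge0$ choose an $(L,4^{-n})$-equivalence $h_n:U\to V$. A tilde denotes the coordinatewise action of a map on the $\ell_q$-sum.

Fix $n$ and put $g=h_n^{-1}h_{n+1}$. On $U\oplus_qU$ let
$$O_s(x,y)=\big(x\cos\tfrac{\pi s}2-y\sin\tfrac{\pi s}2,\ x\sin\tfrac{\pi s}2+y\cos\tfrac{\pi s}2\big).$$
As in Whitehead's lemma, the path
$$(g\oplus I)\,O_s\,(g^{-1}\oplus I)\,O_{-s},\qquad0\le s\le1,$$
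joins the identity to $g\oplus g^{-1}$. It is a $(C,C4^{-n})$-isotopy.

Suppose $e\in\{-1,1\}^{\mathbb N}$ takes each value infinitely often. Pairing coordinates of opposite signs gives a $(C,C4^{-n})$-isotopy of $\ell_q(U)$ from the identity to $\bigoplus_i g^{e_i}$. Split $\mathbb N$ into three infinite sets, and use on them the sign patterns $(1,1,-1)$, $(1,-1,1)$ and $(-1,1,1)$. These patterns sum to $(1,1,1)$, so the composition of the three isotopies joins the identity to $\tilde g$. Composing with $\tilde h_n$ gives a $(C,C4^{-n})$-isotopy $(H_s)_{n\le s\le n+1}$ from $\tilde h_n$ to $\tilde h_{n+1}$.

Normalize by setting $\hat H_sx=\|x\|H_sx/\|H_sx\|$ and $\hat H_s0=0$. Since $\|H_sx\|\ge\|x\|/C$,
$$\|\hat H_sx-\hat H_ty\|\le\|x-y\|+2C\|H_sx-H_ty\|.$$
The inverse of $\hat H_s$ is the normalization of $H_s^{-1}$. Thus $(\hat H_s)_{n\le s\le n+1}$ is a $(C,C4^{-n})$-isotopy of norm-preserving maps.

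Put $s(x)=\log_2\max\{1,\|x\|\}$ and $F(x)=\hat H_{s(x)}x$. This is a bijection, with inverse $y\mapsto\hat H_{s(y)}^{-1}y$. On the annulus $2^n\le\|x\|\le2^{n+1}$ the function $s$ is $2^{1-n}$-Lipschitz. So if the $n$th path satisfies $(L',\delta)$, then on this annulus
$$\|F(x)-F(y)\|\le9L'\|x-y\|+2^{n+2}\delta .$$
By tameness, $F$ is uniformly continuous on each annulus and on the unit ball. Taking $(L',\delta)=(C,C4^{-n})$, for which the additive term tends to zero with $n$, shows that these restrictions have a common modulus of continuity.

A segment of length less than one either has both endpoints in one of these regions, or can be split into two segments that do. Hence $F$ is uniformly continuous. The same argument applies to $F^{-1}$. ∎

### 3.2 A nonlinear map on Tsirelson's space

We use the Figiel–Johnson Tsirelson space. It is reflexive and has a normalized 1-unconditional basis. There is a constant $K_0$ such that
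$$\sum_{i=1}^n\|x_i\|\le K_0\Big\|\sum_{i=1}^nx_i\Big\|\quad\text{whenever }x_1,\dots,x_n\text{ have disjoint supports in }[n,\infty).\tag{2}$$
Inequality (2) follows from the Casazza–Odell theorem that Tsirelson's norm is equivalent to its modified version [CS, Chapter V].

Let $x_1,x_2,\dots$ be finitely many disjointly supported vectors, in decreasing order of norm, with sum $x$. At least $n$ of the first $2n$ are supported in $[n,\infty)$, so $n\|x_{2n}\|\le K_0\|x\|$. Hence $(\sum\|x_i\|^q)^{1/q}\le C_q\|x\|$.

We may therefore pass to the equivalent norm $\sup(\sum_i\|1_{A_i}x\|^q)^{1/q}$, where the supremum is over finite families of disjoint sets. Call the resulting space $S$. Its basis is still normalized and 1-unconditional, (2) holds with a new $K_0$, and
$$\|x+y\|^q\ge\|x\|^q+\|y\|^q\quad\text{for disjointly supported }x,y.\tag{3}$$

A Banach lattice with a lower $q$-estimate, $q<2$, is 2-concave, so its dual is 2-convex [LT, 1.f.7 and 1.d.4]. Thus there is $M\ge 1$ such that, for convex weights $\theta_i$ and $\mu_i\in S^*$,
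$$\Big\|\big(\textstyle\sum_i\theta_i\mu_i^2\big)^{1/2}\Big\|_{S^*}\le M\max_i\|\mu_i\|_{S^*}.\tag{4}$$
Products, powers and maxima of sequences are taken coordinatewise. Put $K=K_0M\ge1$, and let $S_N$ be the subspace of $S$ supported in $[N,\infty)$.

The next map is a relative of the generalized Mazur map of Odell and Schlumprecht [OS]. The comparison of Tsirelson sums with $\ell_p$-sums by nonlinear maps is due to Kalton [K3]. What we need is that, on any given pair of points, the map is close to a single diagonal operator.

**Lemma 3.** For every $\varepsilon>0$ there are $N$ and a positively homogeneous tame map $\varphi:S_N\to\ell_1$ with the following property. For all $u,v\in S_N$ there is $\lambda\in[0,1]^{\mathbb N}$ such that
$$\|\lambda\|_{S^*}\le K,\qquad\langle\lambda,|u-v|\rangle\ge\|u-v\|,$$
$$\|\varphi(u)-\varphi(v)-\lambda(u-v)\|_1\le\varepsilon(\|u\|+\|v\|).$$

*Proof.* Take an integer $m\ge K/\varepsilon$ and put $N=3^m$. Let $B$ be the set of nonnegative elements of $B_{S^*}$ supported in $[N,\infty)$. For $0\le j\le m$, let $M_j$ be the set of maxima of $3^j$ elements of $B$, with repetitions allowed. Partitioning the coordinates according to which element attains the maximum, and applying (2), shows that $M_j\subset K_0B_{S^*}$.

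Let $\Lambda_j$ be the pointwise closure of the set of $\lambda\ge0$ such that $\lambda^2$ is dominated by a finite convex combination of squares of elements of $M_j$. These are increasing compact subsets of $[0,1]^{\mathbb N}$, and they have three properties:

1. $B\subset\Lambda_j\subset KB_{S^*}$, by (4).
2. If $\lambda,\lambda'\in\Lambda_j$, then $((\lambda^2+\lambda'^2)/2)^{1/2}\in\Lambda_j$.
3. For $j<m$, the maximum of three elements of $\Lambda_j$ lies in $\Lambda_{j+1}$. Indeed, a maximum of three convex combinations is at most the convex combination of the maxima with product weights.

Put $p_j(u)=\max_{\lambda\in\Lambda_j}\langle\lambda,|u|\rangle$. Then $\|u\|\le p_0(u)\le\dots\le p_m(u)\le K\|u\|$. Choose a maximizer $\lambda_j^u$ and define
$$\varphi(u)=\frac1m\sum_{j=0}^{m-1}\lambda_j^u\,u .$$

Given $u,v$, let $\mu_j=\max\{\lambda_j^u,\lambda_j^v,\lambda_j^{u-v}\}\in\Lambda_{j+1}$ and $\lambda=\frac1m\sum_{j<m}\mu_j$. The first two required inequalities are immediate. Since $\mu_j\ge\lambda_j^u$,
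$$\|\lambda u-\varphi(u)\|_1=\frac1m\sum_{j<m}\langle\mu_j-\lambda_j^u,|u|\rangle\le\frac1m\sum_{j<m}\big(p_{j+1}(u)-p_j(u)\big)\le\varepsilon\|u\| .$$
The same estimate holds for $v$, which gives the third inequality.

It remains to prove tameness and homogeneity. Fix $j$, let $\xi,\xi'\in\Lambda_j$ be any maximizers for $u,v$ respectively, and put $d=\|u-v\|$. Then $\langle\xi',|u|\rangle\ge p_j(u)-2Kd$. Let $\sigma=(\xi+\xi')/2$ and $\nu=((\xi^2+\xi'^2)/2)^{1/2}$. Property 2 gives $\langle\nu-\sigma,|u|\rangle\le Kd$. Since $(\xi-\xi')^2=4(\nu-\sigma)(\nu+\sigma)$, the Cauchy–Schwarz inequality yields
$$\|\xi u-\xi'v\|_1\le Kd+\langle|\xi-\xi'|,|u|\rangle\le Kd+3K\sqrt{d\|u\|}.$$
For each $\delta>0$, the right side is at most $(K+9K^2/(4\delta))d+\delta\|u\|$. So $\varphi$ is tame. The case $u=v$ shows that $\lambda_j^uu$ does not depend on the choice of maximizer. Hence $\varphi$ is positively homogeneous. ∎

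### 3.3 Two norms on a tree

Let $\Gamma_k=\bigcup_{j=1}^k\mathbb N^j$. Identify each level $\mathbb N^j$ with $\mathbb N$ by a fixed bijection. Let $E_k$ be the space of functions on $\Gamma_k$ with norm
$$\|u\|_E=\sum_{j=1}^k\|u|_{\mathbb N^j}\|_S .$$
It is reflexive, and it satisfies (3) by Minkowski's inequality.

Define a bounded operator $A:\ell_1(\Gamma_k)\to E_k$ by $Ae_t=\sum_{\emptyset\ne s<t}e_s$. Let $Z_k$ be the same vector space as $E_k$, with norm
$$\|z\|_Z=\inf\{\|u\|_E+\|y\|_1:z=u+Ay\}.$$
Similar path-cost norms, with a Hilbert space in place of $E_k$, appear in [O2]. We have
$$\max\{k^{-1}\|z\|_E,\|z\|_\infty\}\le\|z\|_Z\le\|z\|_E,$$
so $Z_k$ is reflexive. The vectors $b_t=e_t+Ae_t$ satisfy $\|b_t\|_Z\le2$. For $t$ of length less than $k$,
$$\|b_{t^\frown n}-b_t\|_Z=1,\qquad b_{t^\frown n}-b_t=e_{t^\frown n}\to0\ \text{ weakly}.\tag{5}$$

Call a finite set $J\subset\Gamma_k$ *initial* if it contains the nonempty initial segments of its elements. Let $P_J$ be the coordinate projection onto $J$, and let $Q_J=I-P_J$. For initial $J$ we have $P_JAe_t=Ae_{\pi(t)}$. Here $\pi(t)=t$ if $t\in J$, and otherwise $\pi(t)$ is the shortest nonempty initial segment of $t$ outside $J$. It follows that $\|P_J\|\le1$ and $\|Q_J\|\le2$ on $Z_k$. The same bounds hold on $E_k$.

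**Lemma 4.** For every $k$ and every $\varepsilon\in(0,\frac12)$, there are an initial set $J$ and a $(3K,4K\varepsilon)$-equivalence $Q_JE_k\to Q_JZ_k$.

*Proof.* Take $N$ and $\varphi$ from Lemma 3. Choose an initial set $J$ containing the first $N$ nodes of every level, and write $Q=Q_J$. Let $\Phi:QE_k\to\ell_1(\Gamma_k)$ act as $\varphi$ on each level. Define
$$H(u)=u+QA\Phi(u).$$

*Bijectivity.* Level $j$ of $QA\Phi(u)$ depends only on the levels of $u$ with index greater than $j$. So $H(u)=z$ has a unique solution, found successively on levels $k,k-1,\dots,1$. This solution is the $k$th iterate of $u\mapsto z-QA\Phi(u)$ starting from $0$. The two norms are equivalent for fixed $k$, so $H$ and $H^{-1}$ are positively homogeneous and tame.

Fix $u,v\in QE_k$ and put $w=u-v$. Lemma 3, applied on each level, gives $\lambda:\Gamma_k\to[0,1]$ such that
$$\|\lambda\|_{E_k^*}\le K,\qquad\sum_t\lambda_t|w_t|\ge\|w\|_E,\qquad\Phi(u)-\Phi(v)=\lambda w+r,$$
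where $\|r\|_1\le\varepsilon(\|u\|_E+\|v\|_E)$. Since $w$ vanishes on $J$, we may set $\lambda=0$ on $J$.

*Upper bound.* From $\|Ay\|_Z\le\|y\|_1$ we obtain
$$\|Hu-Hv\|_Z\le\|w\|_E+2\|\lambda w+r\|_1\le3K\|w\|_E+2\varepsilon(\|u\|_E+\|v\|_E).$$

*Lower bound.* Define $g(\emptyset)=0$ and, recursively,
$$g(t)=(1-\lambda_t)\,g(t^-)+\lambda_t\operatorname{sgn}w_t,\qquad a_t=g(t)-g(t^-).$$
Each step is a convex combination, so $|g|\le1$, whatever the height of the tree. Hence $|a_t|\le2\lambda_t$ and $\|a\|_{E_k^*}\le2K$. By telescoping, $\langle a,Ae_t\rangle=g(t^-)$, so $|\langle a,Ay\rangle|\le\|y\|_1$. Consequently $\|a\|_{Z_k^*}\le2K$.

The functional $a$ vanishes on $J$, and $a_t+\lambda_tg(t^-)=\lambda_t\operatorname{sgn}w_t$. Therefore
$$\langle a,Hu-Hv\rangle=\sum_tw_t\big(a_t+\lambda_tg(t^-)\big)+\langle a,Ar\rangle\ge\sum_t\lambda_t|w_t|-\|r\|_1 .$$
It follows that
$$\|u-v\|_E\le2K\|Hu-Hv\|_Z+\varepsilon(\|u\|_E+\|v\|_E).$$
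Taking $v=0$ gives $\|u\|_E\le4K\|Hu\|_Z$. Substituting this for both $u$ and $v$ shows that $H^{-1}$ satisfies $(2K,4K\varepsilon)$. ∎

### 3.4 Conclusion of the proof

The finite-dimensional spaces $P_JE_k$ and $P_JZ_k$, over all $k$ and all initial $J$, form a countable family. Let $G$ be an $\ell_q$-sum of these spaces in which each occurs infinitely often. Put
$$U=\Big(\sum_kE_k\Big)_{\ell_q}\oplus_qG,\qquad V=\Big(\sum_kZ_k\Big)_{\ell_q}\oplus_qG,$$
and let $Y=\ell_q(U)$ and $X=\ell_q(V)$. These spaces are separable and reflexive.

Given $\varepsilon\in(0,\frac12)$, apply Lemma 4 to each $k$ with parameter $\varepsilon/k$, obtaining sets $J_k$. Split each summand using $P_{J_k}$ and $Q_{J_k}$, and absorb the finite-dimensional parts into $G$. This gives linear isomorphisms
$$U\simeq\Big(\sum_kQ_{J_k}E_k\Big)_{\ell_q}\oplus_qG,\qquad V\simeq\Big(\sum_kQ_{J_k}Z_k\Big)_{\ell_q}\oplus_qG,$$
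which, together with their inverses, have norm at most $3$. The direct sum of the maps from Lemma 4 and the identity of $G$ is a $(3K,4K\varepsilon)$-equivalence between the right-hand sides. It and its inverse are tame because $\varepsilon/k\to0$. By Lemma 2, $X$ and $Y$ are uniformly homeomorphic.

The basis vectors of the copies of $E_k$ and the summands of the copies of $G$ form an unconditional finite-dimensional decomposition of $Y$. Inequality (3) holds for vectors with disjoint supports in this decomposition. Since finitely supported vectors are dense, $\bar\delta_Y(t)\ge(1+t^q)^{1/q}-1$.

Finally, $X$ contains every $Z_k$ isometrically. Regard $B_X$ as the dual ball of $X^*$. Applying (5) to the vectors $b_t/2$ shows that $s_{1/2}^{k-1}B_X\ne\emptyset$ for every $k$. By weak compactness, $s_{1/2}^\omega B_X\neq\emptyset$. Thus $\mathrm{Sz}(X^*)>\omega$, and by (R1) the space $X$ has no equivalent AUC norm. ∎

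## 4. Proof of Theorem C

Following an idea used in [GKL] and [K2], we measure the largest slope of the embedding at large scales. We show that it drops by a fixed amount at each Szlenk derivation of the set of allowed directions.

After rescaling, the embedding satisfies
$$a\|x-y\|-1\le\|f(x)-f(y)\|\le\|x-y\|+1$$
for some $a\in(0,1]$. Fix $\theta\in(0,1)$, and put $\sigma=a\theta/8$ and $\gamma=2\bar\delta_Y(\sigma/4)>0$.

We use the following standard consequence of AUC.

**(∗)** If $(v_n)\subset Y$ is $\sigma$-separated, $\|v_n\|\le b\le2$ and $y^*\in B_{Y^*}$, then $\liminf y^*(v_n)\le b-\gamma$.

To see this, pass to a subsequence converging weakly to some $v$, with $\|v_n-v\|\ge\sigma/2$. If $v\ne0$, then
$$b\ge\|v\|+\|v\|\,\bar\delta_Y\Big(\frac{\sigma}{2\|v\|}\Big)\ge\|v\|+\gamma,$$
because $\bar\delta_Y(t)/t$ is nondecreasing. If $v=0$, then $b\ge\sigma/2\ge\gamma$. In both cases $y^*(v)\le b-\gamma$.

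Let $D_j=s_\theta^jB_X$, computed in the weak topology. When $D_j\ne\emptyset$, put
$$\beta_j=\limsup_{R\to\infty}\ \sup_{x\in X,\ u\in D_j}\frac{\|f(x+Ru)-f(x)\|}R\in[0,1].$$

**Claim.** If $D_{j+1}\neq\emptyset$, then $\beta_{j+1}\le\beta_j-\gamma$.

Fix $\eta\in(0,1)$, and take $m$ from the uniform weak Banach–Saks property for $\eta/2$. Let $R$ be so large that $r=R/m$ satisfies $r\ge1/\sigma$ and
$$\|f(x'+ru')-f(x')\|\le(\beta_j+\eta)r\qquad(x'\in X,\ u'\in D_j).$$

Let $x\in X$ and $u\in D_{j+1}$. Since $B_X$ is weakly metrizable, there are $u_n\in D_j$ converging weakly to $u$ with $\|u_n-u\|\ge\theta/3$. Passing to a subsequence, we may assume that $(u_n)$ is $\theta/4$-separated and that every average of $m$ distinct terms is within $\eta$ of $u$.

Choose $y^*\in B_{Y^*}$ norming $f(x+Ru)-f(x)$. Put $x_0=x$ and $n_0=0$. Given $x_{i-1}$, the vectors
$$v_n=\frac{f(x_{i-1}+ru_n)-f(x_{i-1})}r$$
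are $\sigma$-separated and have norm at most $\beta_j+\eta$. By (∗), there is $n_i>n_{i-1}$ with $y^*(v_{n_i})\le\beta_j+2\eta-\gamma$. Put $x_i=x_{i-1}+ru_{n_i}$.

After $m$ steps we have $\|x_m-(x+Ru)\|\le\eta R$. Summing the increments gives
$$\|f(x+Ru)-f(x)\|\le R(\beta_j+2\eta-\gamma)+\eta R+1 .$$
The lower threshold on $R$ does not depend on $x$ or $u$. Hence $\beta_{j+1}\le\beta_j+3\eta-\gamma$, and letting $\eta\to0$ proves the claim.

It follows that $D_n=\emptyset$ for $n>1/\gamma$. That is,
$$\mathrm{Sz}(X^*,\theta)\le1+\frac1{2\bar\delta_Y(a\theta/32)} .$$
The first two assertions of Theorem C now follow from (R1) and (R2).

For the last assertion, let $X$ coarse Lipschitz embed into a separable reflexive AUC space of nontrivial type. Then $X$ is separable. Ribe's theorem ([R1]; see [BL] for coarse Lipschitz embeddings) says that $X$ is crudely finitely representable in the target, so $X$ has some type $p>1$. Kalton [K1] proved that a space of nontrivial type that coarsely embeds into a reflexive space is reflexive. So $X$ is reflexive.

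Every weakly null sequence in $B_X$ has a subsequence that is either norm null or generates a 2-unconditional spreading model. In such a model, the sum of the first $m$ vectors has norm at most $2T_p(X)m^{1/p}$, where $T_p(X)$ is the type constant. Thus $X$ has the uniform weak Banach–Saks property, and the first assertion applies. ∎
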